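\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathrm{e}}
\newcommand{\I}{\mathrm{i}}
\newcommand{\la}{\lambda}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\per}{\operatorname{per}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[Soliton resolution on infinite-gap backgrounds]{Soliton resolution for the Korteweg--de Vries equation on periodic and almost periodic infinite-gap backgrounds}
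\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the long-time behavior of a localized perturbation of any smooth periodic solution of the Korteweg--de Vries equation and, more generally, of any smooth solution of the Levitan class. Uniformly on the line, the solution splits into solitons and a background whose phase shifts are explicit functions of $x/t$.
\end{abstract}

\maketitle

\section{Introduction}

A rapidly decreasing solution of the Korteweg--de Vries (KdV) equation
\begin{equation}\label{kdv}
q_t=-q_{xxx}+6qq_x
\end{equation}
breaks up into solitons and a remainder which tends to zero; see \cite{ES}, \cite{DVZ}, \cite{GrT}. On an oscillating background the picture is different. Kamvissis and Teschl \cite{KT} found that a perturbed periodic Toda lattice does not return to its background. Along each ray it approaches another point of the isospectral torus, and this point depends on the ray. Solitons were included by Kr\"uger and Teschl \cite{KrT}, and the corresponding result for \eqref{kdv} is due to Mikikits-Leitner and Teschl \cite{MLT}.

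These works apply the steepest descent method of Deift and Zhou \cite{DZ} on a compact Riemann surface, so they require finitely many gaps. A generic smooth periodic potential, however, has all its gaps open \cite{Si}. For infinite-gap backgrounds, scattering theory was developed by Firsova \cite{Fi} in the periodic case and by Grunert \cite{Gr}, \cite{Gr2} in the Levitan class. Global solutions are known to exist (see \cite{La}, and \cite{Ko}, \cite{Zh} for far more general data). To our knowledge their long-time behavior has remained open. In this paper we determine it under the following assumption.

\begin{hypothesis}\label{Hyp}
The numbers $0\le E_0<E_1<\dots$ are the band edges of an unbounded set $\Sigma=[E_0,E_1]\cup[E_2,E_3]\cup\dots$, with gap lengths $\gamma_j=E_{2j}-E_{2j-1}$. Either there are finitely many gaps, or
\begin{enumerate}
\item $\sum_j E_{2j}^l\gamma_j<\infty$ for every $l$, and
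\item $E_{2j+1}-E_{2j-1}>Cj^\alpha$ for some $C,\alpha>0$.
\end{enumerate}
\end{hypothesis}

Let $g(z,w)$ and $\omega(z,\cdot)$ be the Green function and the harmonic measure of $\Omega=\C\setminus\Sigma$, and put $\omega_k(z)=\omega(z,\Sigma\cap[E_0,E_{2k-1}])$. For a bounded real potential $q$ let $L(q)=-\frac{d^2}{dx^2}+q$. We write $m_\pm(q;x,z)$ for the logarithmic derivatives of the Weyl solutions at $\pm\infty$, and $G(q;x,z)=(m_--m_+)^{-1}$ for the diagonal of the resolvent. We omit $x$ when $x=0$.

The isospectral torus $\cT$ consists of the bounded continuous potentials $p$ with spectrum $\Sigma$ which are reflectionless, that is, $\Re G(p;x,\la+\I0)=0$ for every $x$ and a.e.\ $\la\in\Sigma$. Each closed gap contains one Dirichlet eigenvalue $\mu_j$ of $p$. If it lies in the open gap, we put $\sigma_j=\pm1$ according to which of $m_\pm$ has a pole there. By a theorem of Sodin and Yuditskii \cite{SY}, the Abel map
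\begin{equation}\label{abel}
\cA_k(p)=\frac12\sum_j\sigma_j\big(\omega_k(E_{2j-1})-\omega_k(\mu_j)\big)\pmod 1
\end{equation}
is a homeomorphism of $\cT$ onto a product of circles $\R/\Z$, one for each gap. We also need
\begin{equation}\label{defw}
\Lambda(p;z)=\sum_j\sigma_jg(z,\mu_j),\qquad w_\pm(p;z)=|G(p;z)|\,\E^{\mp\Lambda(p;z)}.
\end{equation}
Let $M_0$ and $M_1$ be the harmonic functions on $\Omega$ which vanish on $\Sigma$ and behave like $\Im\sqrt z$ and $4\Im z^{3/2}$ at infinity (Lemma~\ref{lem:BA}). Here $\Im\sqrt z>0$ on $\C\setminus\R_+$. The velocity $v=-M_1/M_0$ extends to a decreasing homeomorphism of $\R$ (Lemma~\ref{lem:v}), whose inverse we call $\zeta$.

Now fix a solution $p(t,x)$ of \eqref{kdv} with values in $\cT$. Let $q(t,x)$ be the solution for which $q(0,\cdot)-p(0,\cdot)$ is a given real Schwartz function. We abbreviate $p^{t,x}=p(t,x+\cdot)$, and likewise for other solutions.

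Let $T$ be the transmission coefficient of $q(0,\cdot)$ relative to $p(0,\cdot)$. Let $\la_1,\la_2,\dots$ be the eigenvalues of $L(q(0,\cdot))$ in $\Omega$, in any order; there may be infinitely many. Put $v_m=v(\la_m)$. The normalized eigenfunctions $e_m$ define norming constants $N_m>0$ through
\[
e_m(x)^2\,\E^{2xM_0(\la_m)}=N_m^2\,w_+(p^{0,x};\la_m)+o(1),\qquad x\to+\infty.
\]
For $s\in\R$ we collect the scattering data below the energy $s$ in
\begin{align}
\tau_s(z)&=\int_{\Sigma\cap(-\infty,s)}\log|T(\la)|\,\omega(z,d\la)+\sum_{\la_m<s}g(z,\la_m),\label{deftau}\\
\beta_k(s)&=\frac1\pi\int_{\Sigma\cap(-\infty,s)}\log|T(\la)|\,\partial_\nu\omega_k(\la)\,d\la+\sum_{\la_m<s}\omega_k(\la_m)\pmod 1.\label{defbeta}
\end{align}
Here $\partial_\nu$ is the upward normal derivative on the upper side of $\Sigma$. Let $p_s$ be the solution of \eqref{kdv} in $\cT$ with $\cA(p_s^{0,0})=\cA(p^{0,0})+\beta(s)$. The $m$th soliton is
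\begin{equation}\label{defU}
U_m(t,x)=p_{\la_m}(t,x)-2\partial_x^2\log\Big(1+\kappa_m\int_x^\infty w_+(p_{\la_m}^{t,y};\la_m)\,\E^{-2M_0(\la_m)(y-v_mt)}dy\Big),
\end{equation}
where $\kappa_m=N_m^2\exp(-2\tau_{\la_m}(\la_m))$. Our main result is the following.

\begin{theorem}\label{main}
Assume Hypothesis~\ref{Hyp}. Then $q$ is bounded on $\R^2$, and:
\begin{enumerate}[\rm(i)]
\item For every $\varepsilon>0$ there are $t_0$, $\rho$, and $m_0$ such that
\[
\big|q(t,x)-p_{\zeta(x/t)}(t,x)\big|<\varepsilon
\]
whenever $t\ge t_0$ and $|x-v_mt|\ge\rho$ for all $m\le m_0$.
\item For every $m$ and every $\rho$,
\[
\lim_{t\to\infty}\ \sup_{|x-v_mt|\le\rho}|q(t,x)-U_m(t,x)|=0.
\]
\end{enumerate}
\end{theorem}

The two statements together cover the whole line. In particular, the rays which correspond to band edges need not be excluded, and no genericity assumption is made. On the other hand we obtain no rate of convergence, whereas \cite{MLT} gives rates and correction terms in the finite-gap case.

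Every smooth periodic background is included. Indeed, the substitution $q(t,x)\mapsto q(t,x+6at)+a$ makes $E_0\ge0$. The gap lengths of a smooth periodic potential decay faster than any power, and the band lengths grow linearly \cite{MT}, so Hypothesis~\ref{Hyp} holds after closed gaps are discarded. All $p_s$ then have the same spatial period as $p$.

The phase shift never vanishes identically for a nonzero perturbation without solitons, and this gives the next statement.

\begin{corollary}\label{cor}
If $\Sigma$ has at least one gap and $q(0,\cdot)\ne p(0,\cdot)$, then
\[
\liminf_{t\to\infty}\|q(t,\cdot)-p(t,\cdot)\|_\infty>0.
\]
\end{corollary}

Our starting point is the idea of \cite{Gr}. The Dirichlet eigenvalues are confined to gaps of summable length. Hence products of Weyl solutions can be estimated uniformly on $\cT$, and contours can be pushed to infinity through the middles of the bands. The resulting transformation operators control the Jost solutions at all band edges at once, although only at a fixed time. We turn this into bounds which are uniform in time, and then pass to weak limits in the scattering relations. The oscillating terms disappear, and the Abel map identifies what remains.

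Several other ideas are borrowed. The form of the answer and the monotone velocity come from \cite{KT}, \cite{KrT}, \cite{MLT}. The use of Hardy classes on $\Omega$ follows \cite{SY} and \cite{VY}, and the study of limit profiles is in the spirit of Remling \cite{Re}. The bound on the trace formula by the reflection coefficient goes back to \cite{GHS}.

\section{The background operators and their KdV flow}

We begin with known facts, for which we refer to \cite{Le}, \cite{Cr}, \cite{SY}, and \cite{BDGL}. With the topology of locally uniform convergence, $\cT$ is compact and homeomorphic to the set of divisors $(\mu_j,\sigma_j)$, the two signs being identified at the ends of a gap. Each derivative of $p$ is bounded uniformly on $\cT$. Every point of $\cT$ is the initial value of a smooth solution of \eqref{kdv} which stays in $\cT$. The reflectionless property is equivalent to $m_+=\overline{m_-}$ a.e.\ on $\Sigma$. Moreover,
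\begin{equation}\label{prod}
G(p;z)=\frac{\I}{2\sqrt{z-E_0}}\prod_j\frac{z-\mu_j}{\sqrt{(z-E_{2j-1})(z-E_{2j})}},
\end{equation}
the trace formula $p(0)=E_0+\sum_j(E_{2j-1}+E_{2j}-2\mu_j)$ holds, and the Dubrovin equations give $|\partial_x\mu_j|\lesssim\gamma_jE_{2j}^{1/2}$. All estimates in this section are uniform on $\cT$.

Choose $d>0$ such that every band has length at least $4d$. Let $\cO$ be the set of points at distance at least $d$ from all gaps. Choose radii $r_n\to\infty$ such that the circles $|z|=r_n$ stay at distance at least $2d$ from the gaps. From \eqref{prod} we obtain
\begin{equation}\label{Gamma}
|G(p;z)|\lesssim\Gamma(z):=|z-E_0|^{-1/2}\Big(1+\sum_j\frac{\gamma_j}{|z-E_{2j-1}|}+\sum_j\frac{\gamma_j}{|z-E_{2j}|}\Big)^{1/2}
\end{equation}
and
\begin{equation}\label{Gasy}
G(p;z)=\frac{\I}{2\sqrt z}\Big(1+\frac{p(0)}{2z}+O(z^{-2})\Big),\qquad z\to\infty,\quad z\in\cO.
\end{equation}
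For $z_0<E_0$ the harmonic measure is given by the standard formula
\begin{equation}\label{harm}
\omega(z_0,d\la)=\frac{|G(p_*;\la)|\,d\la}{\pi G(p_*;z_0)(\la-z_0)},
\end{equation}
where the Dirichlet eigenvalues of $p_*\in\cT$ are the critical points of $g(\cdot,z_0)$.

Next, let $z$ have distance at least $d$ from the $j$th gap. Then $g(\cdot,z)$ is bounded by a constant in the $d/2$-neighborhood of this gap, as one sees by comparing $\Omega$ with the complement of an adjacent piece of a band. It vanishes on the two adjacent bands. Comparison with $|\Im\sqrt{(\cdot-E_{2j-1})(\cdot-E_{2j})}|$ therefore gives $g(\mu_j,z)\lesssim\gamma_j$. Hence $\Lambda$ is bounded on $\cO$, and by dominated convergence it tends to zero as $z\to\infty$ in $\cO$. The functions $w_\pm$ are continuous on $\cT\times\Omega$. Locally in $z$, $w_\pm^{1/2}$ is the modulus of a holomorphic function, which vanishes exactly at the poles of $m_\pm$.

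The Lax pair for \eqref{kdv} is
\begin{equation}\label{lax}
-y''+qy=zy,\qquad y_t=(2q+4z)y'-q'y.
\end{equation}
For a smooth solution whose derivatives are bounded on bounded time intervals, the second equation takes Weyl solutions to Weyl solutions \cite{Ry}. Let $\psi_\pm(t,x,z)$ be the Weyl solutions of $p$ which satisfy \eqref{lax} and $\psi_\pm(0,0,z)=1$. In the interior of the bands we have $\psi_-=\overline{\psi_+}$.

\begin{lemma}\label{lem:BA}
There are unique harmonic functions $M_0$, $M_1$ on $\Omega$ which vanish on $\Sigma$ and satisfy $M_0=\Im\sqrt z+o(1)$ and $M_1=4\Im z^{3/2}+o(1)$ as $z\to\infty$ in $\cO$. They are invariant under $z\mapsto\bar z$, we have $0<M_0\lesssim1+|z|^{1/2}$, and
\begin{equation}\label{BA}
|\psi_\pm(t,x,z)|^2=\frac{w_\pm(p^{t,x};z)}{w_\pm(p^{0,0};z)}\,\E^{\mp2(xM_0(z)+tM_1(z))}.
\end{equation}
\end{lemma}

\begin{proof}
The vector $(\psi_\pm,\psi_\pm')$ arises from $(1,m_\pm(p^{0,0};z))$ by applying an entire unimodular matrix. Hence $\psi_\pm$ is meromorphic on $\Omega$, and its divisor consists of the poles of $m_\pm(p^{t,x};\cdot)$ minus those of $m_\pm(p^{0,0};\cdot)$. Also, $\psi_+\psi_-=G(p^{t,x};z)/G(p^{0,0};z)$. It follows that
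\[
h=\log|\psi_+/\psi_-|+\Lambda(p^{t,x};z)-\Lambda(p^{0,0};z)
\]
is harmonic on $\Omega$ and vanishes in the interior of the bands. At an edge $E_n$ it grows at most logarithmically. By reflection in the variable $\sqrt{z-E_n}$ it vanishes there too.

By \eqref{lax}, the derivatives of $\log(\psi_+/\psi_-)$ with respect to $x$ and $t$ are $-1/G$ and $-(2p+4z)/G$. Thus \eqref{Gasy} gives $h=-2\Im(x\sqrt z+4tz^{3/2})+o(1)$ in $\cO$. The maximum principle in the discs $|z|<r_n$ shows that these properties determine $h$. So $h$ is linear in $(t,x)$, say $h=-2(xM_0+tM_1)$, which is \eqref{BA}. The bounds on $M_0$ follow from the maximum principle in discs bounded by circles in $\cO$.
\end{proof}

\begin{lemma}\label{lem:v}
The function $v=-M_1/M_0$ extends continuously to $\C$, and its restriction to $\R$ is a decreasing homeomorphism onto $\R$.
\end{lemma}

\begin{proof}
Continuity follows from reflection and Hopf's lemma, used in the variable $\sqrt{z-E_n}$ at an edge. On the bands, $v=-\partial_\nu M_1/\partial_\nu M_0$.

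Fix $c\in\R$ and put $H=M_1+cM_0$ and $f=2\I\partial_zH$. The function $f$ is holomorphic on $\Omega$, real on the bands, and imaginary on $\R\setminus\Sigma$. It is $O(|z-E_n|^{-1/2})$ at the edges. By Rolle's theorem it has a zero $\nu_j$ in each open gap. Let $G_\nu$ be the product \eqref{prod} with $\mu_j=\nu_j$. Then $F=f/G_\nu$ is entire. Interior estimates give $f=6\sqrt z+O(1)$ on the circles $|z|=r_n$, so $F$ is a polynomial of degree one.

Suppose $v(\la)=c$. If $\la\in\Sigma$, edges included, then $F(\la)=0$. If $\la\notin\Sigma$, then $H(\la)=0$, and Rolle's theorem gives an additional critical point of $H$ in the same component of $\R\setminus\Sigma$. This is a zero of $F$. Two different solutions of $v(\la)=c$ would produce two zeros of $F$ in this way, so $v$ is injective.

Finally, $v(-\kappa^2)\sim4\kappa^2$ as $\kappa\to\infty$. Also $v(r_n)\to-\infty$, because $\partial_\nu M_1(r_n)\to\infty$ and $0<\partial_\nu M_0(r_n)\to0$.
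\end{proof}

We now recall the Smirnov class (see \cite{Ha}). Let $\cN$ consist of the functions $U$ on $\Omega$ with $U(\bar z)=U(z)$ which are locally of the form $\log|F|$, with $F\not\equiv0$ holomorphic, and which are majorized by a Poisson integral. The last condition holds if $\E^{\delta U}$ has a harmonic majorant for some $\delta>0$. Every $U\in\cN$ has integrable boundary values, and
\begin{equation}\label{fact}
U(z)=\int_\Sigma U(\la)\,\omega(z,d\la)-\sum_{F(w)=0}g(z,w)-S(z).
\end{equation}
Here $S\ge0$ is a harmonic function whose boundary values vanish a.e. We call it the singular part of $U$.

\begin{lemma}\label{lem:sing}
Let $U\in\cN$ be continuous and finite up to the interior of the bands. Suppose that $U(E_n+\I y)\ge C_n\log y$ as $y\downarrow0$ for every $n$, and that $U(-\kappa^2)\ge-C\log\kappa$ as $\kappa\to\infty$. Then $S=0$.
\end{lemma}

\begin{proof}
The last two terms in \eqref{fact} have the same sign, so $S$ tends to zero at interior points of the bands. Hence the Martin representation of $S$ contains only the kernels attached to the edges and to infinity. The latter kernel is $M_0$. A positive coefficient would force $S(E_n+\I y)\gtrsim y^{-1/2}$ or $S(-\kappa^2)\gtrsim\kappa$. The Poisson integral in \eqref{fact} is of smaller order in both cases: at $E_n$ by the usual half-plane estimate in the variable $\sqrt{z-E_n}$, and at infinity by \eqref{harm} and dominated convergence. This contradicts the lower bounds on $U$.
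\end{proof}

Let $E_n'$ be the point at distance $d$ from $E_n$ in the same band. The function $\Re\big((z-E_n')/(z-E_n)\big)^{1/4}$ is positive and harmonic on $\Omega$, and it is comparable to $|z-E_n|^{-1/4}$ near $E_n$. Since $\sum_j\gamma_j^{1/4}<\infty$, a convergent sum of such functions and a constant majorizes $\Gamma^{1/2}$. Thus $\log|G(p;\cdot)|\in\cN$, and by Lemma~\ref{lem:sing} it has no singular part. Consequently $\frac12\log w_\pm$ has none either, and
\begin{equation}\label{wbound}
w_\pm(p;z)\lesssim\Gamma_*(z):=\exp\int_\Sigma\log\Gamma(\la)\,\omega(z,d\la).
\end{equation}
Near a fixed edge $E_n$ we have $\Gamma_*(z)\lesssim|z-E_n|^{-1/2}$. Conversely, $w_\pm(p;z)\gtrsim|z-E_n|^{-1/2}$ near $E_n$, as long as the Dirichlet eigenvalues of $p$ keep a fixed distance from $E_n$.

For a function $U$ which is locally the logarithm of the modulus of a meromorphic function, put
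\[
\per_k U=\frac1{2\pi}\oint\frac{\partial U}{\partial n}\,ds\pmod1.
\]
The integral runs over a loop in $\Omega$ which separates $\Sigma\cap[E_0,E_{2k-1}]$ from the rest of $\Sigma$, and $n$ is the outer normal. The periods vanish if the meromorphic function is single valued. The flux of $g(\cdot,w)$ through the loop, divided by $2\pi$, is $\omega_k(w)-1$ for $w$ inside and $\omega_k(w)$ for $w$ outside. Together with \eqref{prod} this gives
\begin{equation}\label{per}
\per\big(\tfrac12\log w_+(p;\cdot)\big)=\cA(p),\qquad \per\tau_s=\beta(s).
\end{equation}
Taking periods in \eqref{BA} recovers the linearization
\begin{equation}\label{lin}
\cA(p^{t,x})=\cA(p^{0,0})+\per(xM_0+tM_1).
\end{equation}
In particular, $\cA(p_s^{t,x})=\cA(p^{t,x})+\beta(s)$ for all $t$ and $x$. Moreover, two elements of $\cT$ whose difference tends to zero at $+\infty$ are equal.

\section{Jost solutions and estimates which are uniform in time}

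The difference $u=q-p$ solves $u_t=-u_{xxx}+6uu_x+6(pu)_x$. Since all derivatives of $p$ are bounded, the classical energy method gives a local solution in $H^\infty(\R)$. Gronwall's inequality, applied in turn to
\[
\int u^2dx,\qquad\int\big(\tfrac12u_x^2+u^3+3pu^2\big)dx,\qquad\int\big(\tfrac12u_{xx}^2+5uu_x^2\big)dx,
\]
bounds the $H^2$ norm on bounded time intervals, so the solution is global. By Kato's weighted estimates \cite{Ka} it depends smoothly on $t$ in the Schwartz class. It is the only solution which is bounded on bounded time intervals \cite{CKV}.

We can therefore use the following result at each fixed time.

\begin{theorem}[\cite{Gr}; \cite{BET} for finitely many gaps]\label{thm:K}
Let $p\in\cT$, and let $q$ be real and continuous with $\int(1+x^2)|q-p|\,dx<\infty$. Then the Jost solutions of $q$ are obtained from the Weyl solutions of $p$ by
\[
\phi_\pm(x,z)=\psi_\pm(x,z)\pm\int_x^{\pm\infty}K_\pm(x,y)\psi_\pm(y,z)\,dy.
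\]
The kernels are real and satisfy $|K_\pm(x,y)|\le\pm C_\pm(x)\int_{(x+y)/2}^{\pm\infty}|q-p|$, where $C_\pm$ is continuous, positive, and decreasing as $x\to\pm\infty$.
\end{theorem}

Let $\phi_\pm(t,x,z)$ be the Jost solutions built from $\psi_\pm(t,x,z)$, and put
\[
D_\pm=\frac{\phi_\pm}{\psi_\pm},\qquad \Phi_\pm(t,x,z)=|D_\pm(t,x,z)|\,w_\pm(p^{t,x};z)^{1/2}.
\]
The functions $D_\pm$ are meromorphic on $\Omega$, and $\Phi_\pm$ is locally the modulus of a holomorphic function. Theorem~\ref{thm:K} and \eqref{BA} give
\begin{equation}\label{Dest}
|D_\pm-1|\,w_\pm(p^{t,x};z)^{1/2}\le\pm\sup_{\cT}w_\pm(\cdot\,;z)^{1/2}\int_x^{\pm\infty}|K_\pm(t,x,y)|\,\E^{-M_0(z)|x-y|}dy.
\end{equation}
By \eqref{wbound} we conclude that $\log\Phi_\pm(t,x,\cdot)\in\cN$.

For nonreal $z$ we have $D_\pm=\exp\big(-\int_x^{\pm\infty}(m_\pm(q)-m_\pm(p))\big)$. Both Weyl functions obey the conservation law $\partial_tm=\partial_x((2q+4z)m-q')$ for their respective potentials. It follows that $\phi_\pm$ solves \eqref{lax}. Hence Wronskians do not depend on $t$, and neither does
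\[
T(z)^{-1}=\frac{W(\phi_-,\phi_+)}{W(\psi_-,\psi_+)},\qquad W(f,h)=fh'-f'h.
\]
As usual, $1/T$ is holomorphic on $\Omega$, and its zeros are simple and lie at the eigenvalues $\la_m$. By definition,
\begin{equation}\label{GDD}
G(q^{t,x};z)=T D_+D_-\,G(p^{t,x};z),\qquad \Phi_+\Phi_-=|G(q^{t,x};z)/T|.
\end{equation}
In the interior of the bands we have the scattering relations $T\phi_\mp=\overline{\phi_\pm}+R_\pm\phi_\pm$. The coefficients are continuous and independent of $t$, with $T\ne0$ and $|R_\pm|^2=1-|T|^2=:|R|^2$. With $\eta=\psi_+/\psi_-$ the relations read
\begin{equation}\label{scat}
TD_-=\overline{D_+}+R_+\eta D_+,\qquad TD_+=\overline{D_-}+R_-\eta^{-1}D_-.
\end{equation}

\begin{lemma}\label{lem:T}
The function $-\log|T|$ belongs to $\cN$ and has no singular part. In particular, \eqref{deftau} converges, and so does \eqref{defbeta}, modulo $1$.
\end{lemma}

\begin{proof}
Take $t=0$. After multiplication by $w_\pm(p^{0,0};z)^{1/2}$, the solutions $\psi_\pm$ have a Wronskian of modulus one. With $\kappa=1+|z|^{1/2}$, the differential equation gives $|\phi_\pm'(0)|\lesssim\kappa\max_{|y|\le1/\kappa}|\phi_\pm(y)|$. Since $M_0\lesssim\kappa$, \eqref{Dest} yields $|1/T|\lesssim\kappa\Gamma_*$. Thus $-\log|T|\in\cN$.

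It remains to check the lower bounds in Lemma~\ref{lem:sing}. By \eqref{Dest} and \eqref{GDD}, $T(-\kappa^2)\to1$. Now fix an edge $E_n$. The Dirichlet eigenvalues of $p^{0,x}$ cannot stay at $E_n$ for all $x$. By almost periodicity they keep a fixed distance from $E_n$ for some arbitrarily large values $x_1$ of $x$. For such an $x_1$, if it is large enough, \eqref{Dest} and the bounds after \eqref{wbound} give $|D_+(0,x_1,z)|\ge1/2$ near $E_n$.

At $z=E_n+\I y$, Weyl functions are $O(1/y)$, and so are $G$ and $1/G$. Hence $\phi_+(x_1)/\phi_+(0)$ and $\psi_+(0)/\psi_+(x_1)$ are $O(1/y)$, and $|D_+(0,0,z)|\gtrsim y^2$. The same holds for $D_-$, and \eqref{GDD} gives $|1/T(z)|\gtrsim y^6$.
\end{proof}

\begin{lemma}\label{lem:R}
We have $\int_\Sigma|R(\la)|\,d\la<\infty$.
\end{lemma}

\begin{proof}
Take $t=0$. Since $|R|\le1$, we may discard a set of finite measure. So assume that $\la=k^2$ is large and has distance at least $\gamma_jE_{2j}$ from the $j$th gap, for every $j$. Then \eqref{prod} and the bound on $\partial_x\mu_j$ give, uniformly in $x$,
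\[
G(p;x,\la)=\frac{\I}{2k}\big(1+O(k^{-2})\big),\qquad \frac{G'}{G}=O(k^{-1}).
\]
Hence $m_+(p;x,\la)=(G'-1)/(2G)=\I k+O(k^{-1})$ and $|\psi_\pm|\asymp1$. Variation of constants and Gronwall's inequality give $|\phi_+|\lesssim1$.

Put $\delta=u/(2\I k)+u'/(4k^2)$ and $\chi=\psi_+\exp(-\int_x^\infty\delta)$. Then $|\chi|\asymp1$ and $\chi''=(q-\la+r)\chi$, where
\[
r=\frac{u''}{4k^2}+2(m_+-\I k)\delta+\delta^2,\qquad\|r\|_{L^1}\lesssim k^{-2}.
\]
The Wronskian $W(\phi_+,\chi)$ has derivative $r\phi_+\chi$ and tends to zero at $+\infty$. At $-\infty$ we have $T\phi_+=\psi_++R_-\psi_-+o(1)$, so the modulus of the Wronskian tends to a quantity comparable to $k|R/T|$. Therefore $|R|\lesssim k^{-3}$, which is integrable in $\la$.
\end{proof}

\begin{lemma}\label{lem:q}
The functions $q(t,\cdot)$, $t\in\R$, are uniformly bounded and uniformly equicontinuous.
\end{lemma}

\begin{proof}
Let $\xi(\la)=\frac1\pi\arg G(q^{t,x};\la+\I0)\in[0,1]$. On $\Sigma$, \eqref{GDD} and \eqref{scat} give
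\begin{equation}\label{Gband}
G(q^{t,x};\la)=|D_+|^2\,G(p^{t,x};\la)\big(1+R_+\eta D_+/\overline{D_+}\big),
\end{equation}
so $|1-2\xi|\le|R|$ there. The spectrum does not depend on $t$, and $\xi=0$ below it. The gaps have finite total length. By Lemma~\ref{lem:R}, the function $\Xi=1_{(0,\infty)}-2\xi$ therefore has an integrable majorant $Z$ which is independent of $(t,x)$ and vanishes near $-\infty$.

For large $\kappa$, the exponential representation of the Herglotz function $G$ reads
\[
q_\kappa(t,x):=-2\kappa^2\log\big(2\kappa G(q^{t,x};-\kappa^2)\big)=\int\frac{\kappa^2}{\la+\kappa^2}\,\Xi(\la)\,d\la .
\]
Since $2\kappa G=1-q/(2\kappa^2)+o(\kappa^{-2})$, we get $q(t,x)=\int\Xi$. Hence $|q|\le\|Z\|_{L^1}$, and $q_\kappa\to q$ uniformly on $\R^2$. For fixed large $\kappa$, the derivative $\partial_xq_\kappa=-2\kappa^2(m_++m_-)$ is bounded on $\R^2$. This gives the equicontinuity.
\end{proof}

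\begin{lemma}\label{lem:Phi}
Put $O_T(z)=\exp\int_\Sigma\log|T(\la)|\,\omega(z,d\la)$ and fix $z_0<E_0$. There are positive harmonic functions $h_{t,x}$ on $\Omega$ with $\sup_{t,x}h_{t,x}(z_0)<\infty$ and
\[
O_T(z)\,\Phi_\pm(t,x,z)\le h_{t,x}(z)^2.
\]
Moreover, $\sup_{t,x}\int_I\Phi_\pm(t,x,\la)^2d\la<\infty$ for every compact interval $I$ in the interior of a band.
\end{lemma}

\begin{proof}
On $\Sigma$, the constancy of $W(\overline{\phi_\pm},\phi_\pm)$ gives $\pm\Im m_\pm(q)=1/(2\Phi_\pm^2)$. Combining this with \eqref{GDD} we find
\[
\Im G(q^{t,x};\la)=|G|^2\Im(m_+-m_-)=\tfrac12|T|^2(\Phi_+^2+\Phi_-^2).
\]
By Lemma~\ref{lem:q}, the integral $\int_\Sigma\Im G(q^{t,x};\la)(1+\la)^{-1}d\la$ is bounded uniformly in $(t,x)$. This proves the second claim.

Since $\log\Phi_\pm\in\cN$, formula \eqref{fact} and Jensen's inequality give
\[
(O_T\Phi_\pm)^{1/2}\le h_{t,x}(z):=\int_\Sigma\big(2\Im G(q^{t,x};\la)\big)^{1/4}\omega(z,d\la).
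\]
By \eqref{harm} we have $\omega(z_0,d\la)\lesssim\Gamma(\la)(1+\la)^{-1}d\la$. As $\int_\Sigma\Gamma^{4/3}(1+\la)^{-1}d\la<\infty$, H\"older's inequality bounds $h_{t,x}(z_0)$.
\end{proof}

\section{Derivation of the long-time asymptotics}

Let $t_n\to\infty$, let $x_n\in\R$ be arbitrary, and put $s_n=\zeta(x_n/t_n)$. On a disc in $\Omega$ we can multiply $\phi_\pm(t_n,x_n+x,z)$ by a function of $z$ so as to obtain solutions $f_\pm^n(x,z)$ for the potential $q^{t_n,x_n}$ which are holomorphic in $z$ and satisfy
\begin{equation}\label{fn}
|f_\pm^n(x,z)|=\Phi_\pm(t_n,x_n+x,z)\,\E^{\mp xM_0(z)},\qquad|W(f_-^n,f_+^n)|=1/|T(z)|.
\end{equation}
By Lemma~\ref{lem:Phi} and Harnack's inequality, $\Phi_\pm$ is bounded uniformly in $(t,x)$ on compact subsets of $\Omega$. Using also Lemma~\ref{lem:q}, we may pass to a subsequence along which the following hold:
\begin{itemize}
\item $s_n\to s\in[-\infty,\infty]$, and $x_n-v_mt_n\to\ell_m\in[-\infty,\infty]$ for every $m$;
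\item $q^{t_n,x_n}\to q_\infty$ and $p^{t_n,x_n}\to p_\infty\in\cT$ locally uniformly;
\item the translates of $\Phi_\pm$ converge locally uniformly on $\R\times\Omega$, and those of $D_\pm$ on $\R\times\C_+$;
\item on each disc of a countable cover of $\Omega$, the $f_\pm^n$ converge locally uniformly.
\end{itemize}
We mark the limits by the superscript $\infty$. The functions $f_\pm^\infty$ are Weyl solutions of $q_\infty$, and \eqref{GDD} and \eqref{fn} persist in the limit. By Lemma~\ref{lem:Phi} and Harnack's theorem, $\log\Phi_\pm^\infty(x,\cdot)\in\cN$.

\begin{lemma}\label{lem:weak}
The potential $q_\infty$ is reflectionless on $\Sigma$. For every $x$ and a.e.\ $\la\in\Sigma$,
\[
\Phi_+^\infty(x,\la)^2=|G(q_\infty;x,\la)|\cdot\begin{cases}1,&\la>s,\\ |T(\la)|^{-2},&\la<s.\end{cases}
\]
\end{lemma}

\begin{proof}
Fix $x$, and let $D_\pm^n$ and $\eta_n$ be the values of $D_\pm$ and $\eta$ at $(t_n,x_n+x)$. Let $I=[a,b]\subset(s,\infty)$ lie in the interior of a band. By Lemma~\ref{lem:v} there is a closed rectangle $Q\subset\overline{\C_+}$ with base $I$ on which $x_n-v(z)t_n\to+\infty$ uniformly. By \eqref{BA},
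\[
|\eta_n(z)|\lesssim\exp\big(-2M_0(z)(x_n-v(z)t_n)\big),\qquad z\in Q.
\]
So $\eta_n$ is uniformly bounded on $Q$ and tends to zero on $Q\setminus I$.

Put $F_\pm^n=(z-a)^2(z-b)^2D_\pm^n$. These functions are holomorphic inside $Q$ and continuous on $Q$. On $Q$, the functions $O_T$ and $w_\pm$ are bounded below, and $h_{t,x}\lesssim1/\Im z$ by Harnack's inequality. Hence Lemma~\ref{lem:Phi} shows that the $F_\pm^n$ are uniformly bounded on the three other sides of $Q$ and are bounded in $L^2(I)$. They thus form a bounded sequence in the Hardy space of $Q$. Consequently their boundary values converge weakly in $L^2(I)$ to those of the limit function.

For a polynomial $P$, Cauchy's theorem moves $\int_IP\eta_nF_+^n\,d\la$ to the three other sides. There the integral tends to zero by dominated convergence. Thus $\eta_nF_+^n\to0$ weakly in $L^2(I)$, and the first relation in \eqref{scat} becomes
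\[
TD_-^\infty=\overline{D_+^\infty}\quad\text{a.e.\ on }\Sigma\cap(s,\infty).
\]
For $I\subset(-\infty,s)$ the same argument applies to $\eta_n^{-1}$. The second relation then gives
\[
TD_+^\infty=\overline{D_-^\infty}\quad\text{a.e.\ on }\Sigma\cap(-\infty,s).
\]
By \eqref{GDD}, the quotient $G(q_\infty;x,\la)/G(p_\infty;x,\la)$ equals $|D_+^\infty|^2$ in the first case and $|TD_+^\infty|^2$ in the second. Both claims follow.
\end{proof}

\begin{lemma}\label{lem:eig}
If $\ell_m=\mp\infty$, then $f_\pm^\infty(\cdot,\la_m)\equiv0$. The spectrum of $L(q_\infty)$ contains $\Sigma$ and is contained in $\Sigma\cup\{\la_m:|\ell_m|<\infty\}$.
\end{lemma}

\begin{proof}
At $\la_m$ the two Jost solutions, normalized by $w_\pm(p^{0,0};z)^{1/2}$, are proportional. Both solve \eqref{lax}, so the factor does not depend on $t$. Hence there is $b_m>0$ with
\begin{equation}\label{bm}
|f_-^n(x,\la_m)|=b_m\,\E^{-2M_0(\la_m)(x_n-v_mt_n)}\,|f_+^n(x,\la_m)|.
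\end{equation}
Both sequences $f_\pm^n(x,\la_m)$ are bounded, which gives the first claim.

The Wronskian of $f_\pm^\infty$ vanishes only at the points $\la_m$, and to first order. If $\ell_m$ is infinite, we may divide the vanishing solution by $z-\la_m$. Then we see that $G(q_\infty;x,\cdot)$ is holomorphic at $\la_m$ for all $x$. Finally, $\Im G(q_\infty;\la)>0$ a.e.\ on $\Sigma$ by Lemma~\ref{lem:weak}, so $\Sigma$ lies in the spectrum.
\end{proof}

We can now identify the limit away from the solitons.

\begin{lemma}\label{lem:free}
Let $t_n\to\infty$ and $|x_n-v_mt_n|\to\infty$ for every $m$. Then $q^{t_n,x_n}-p_{s_n}^{t_n,x_n}\to0$ locally uniformly. For every $z\in\Omega$,
\[
\Phi_+(t_n,x_n,z)^2-\E^{-2\tau_{s_n}(z)}\,w_+(p_{s_n}^{t_n,x_n};z)\to0 .
\]
\end{lemma}

\begin{proof}
It suffices to argue along a subsequence as above. By Lemmas~\ref{lem:weak} and \ref{lem:eig}, $q_\infty\in\cT$. For each $m$ and large $n$, the inequality $\la_m<s_n$ holds if and only if $\ell_m=-\infty$. By Lemma~\ref{lem:T} and dominated convergence, $\tau_{s_n}$ converges locally uniformly on $\Omega\setminus\{\la_m\}$ to
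\[
\tau(z)=\int_{\Sigma\cap(-\infty,s)}\log|T(\la)|\,\omega(z,d\la)+\sum_{\ell_m=-\infty}g(z,\la_m).
\]

By \eqref{BA}, the potential $q_\infty$ has Weyl solutions which are locally holomorphic in $z$, have modulus $w_\pm(q_\infty(x+\cdot);z)^{1/2}\E^{\mp xM_0}$, and have a Wronskian of modulus one. The $f_\pm^\infty$ are holomorphic multiples of these. Hence
\[
V_\pm(z)=\log\Phi_\pm^\infty(0,z)-\tfrac12\log w_\pm(q_\infty;z)
\]
is locally the logarithm of the modulus of a holomorphic function, and $V_++V_-=-\log|T|$. By Lemma~\ref{lem:eig}, the zeros belonging to $V_+$ are exactly the $\la_m$ with $\ell_m=-\infty$, and they are simple. By Lemma~\ref{lem:weak}, the boundary values of $V_+$ are $-\log|T|$ for $\la<s$ and zero for $\la>s$.

The singular parts of $\log\Phi_\pm^\infty(0,\cdot)$ are nonnegative. Their sum is the singular part of $\log|G(q_\infty;\cdot)|-\log|T|$, which is zero. So both vanish, and \eqref{fact} yields $V_+=-\tau$, that is,
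\begin{equation}\label{limit}
\Phi_+^\infty(0,z)^2=\E^{-2\tau(z)}\,w_+(q_\infty;z).
\end{equation}

Since $D_+$ is single valued, \eqref{per} gives $\per\log\Phi_+(t_n,x_n,\cdot)=\cA(p^{t_n,x_n})$. In the limit this becomes $\per\log\Phi_+^\infty(0,\cdot)=\cA(p_\infty)$. Taking periods in \eqref{limit} we obtain
\[
\cA(q_\infty)=\cA(p_\infty)+\per\tau=\lim_{n\to\infty}\big(\cA(p^{t_n,x_n})+\beta(s_n)\big)=\lim_{n\to\infty}\cA(p_{s_n}^{t_n,x_n}).
\]
As $\cA$ is a homeomorphism, $p_{s_n}^{t_n,x_n}\to q_\infty$. The second claim now follows from \eqref{limit}.
\end{proof}

It remains to treat the rays along which the solitons travel.

\begin{lemma}\label{lem:sol}
Let $t_n\to\infty$ and $x_n=v_mt_n$. Then $q^{t_n,x_n}-U_m^{t_n,x_n}\to0$ locally uniformly.
\end{lemma}

\begin{proof}
Again we pass to a subsequence as above, and we assume in addition that $p_{\la_m}^{t_n,x_n}\to\tilde p\in\cT$. Write $M=M_0(\la_m)$. Since $v$ is injective, $\ell_{m'}$ is infinite for $m'\ne m$.

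The second equation in \eqref{lax} preserves the $L^2$ norm of an eigenfunction. Thus the normalized eigenfunction of $L(q^{t_n,x_n})$ has modulus $N_m|f_+^n(x,\la_m)|$. By \eqref{fn} and \eqref{bm} this is $O(\E^{-M|x|})$, uniformly in $n$. Therefore $L(q_\infty)$ has a real normalized eigenfunction $e$ at $\la_m$, with
\begin{equation}\label{elim}
e(x)^2=N_m^2\,\Phi_+^\infty(x,\la_m)^2\,\E^{-2Mx}.
\end{equation}

We remove this eigenvalue by double commutation \cite{GeT}. Put
\[
F(x)=\int_{-\infty}^xe(y)^2dy,\qquad\hat e=e/F,\qquad\hat q=q_\infty-2(\log F)''.
\]
The differential equation gives $e^2+e'^2\lesssim F$, so $\hat q$ is bounded and continuous. For $z\neq\la_m$, the map
\[
y\mapsto y+\hat e\,\frac{W(e,y)}{z-\la_m}
\]
is a bijection from the solutions for $q_\infty$ onto the solutions for $\hat q$. It preserves Weyl solutions and is real for real $z$. Hence $\hat q$ is reflectionless on $\Sigma$ and has no spectrum in $\Omega\setminus\{\la_m\}$.

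At $\la_m$, the function $\hat e$ is a solution for $\hat q$ with $1+\int_x^\infty\hat e^2=1/F$. It is square integrable at $+\infty$ but not at $-\infty$, so $\la_m$ is not an eigenvalue of $L(\hat q)$. Thus $\hat q\in\cT$, and
\begin{equation}\label{qinf}
q_\infty=\hat q-2\partial_x^2\log\Big(1+\int_x^\infty\hat e(y)^2dy\Big).
\end{equation}

To identify $\hat q$ and $\hat e$, take any sequence $X_l\to+\infty$. If $n_l$ grows fast enough, then Lemma~\ref{lem:free} applies to the points $(t_{n_l},x_{n_l}+X_l)$. The associated energies tend to $\la_m$ from below. As $\la_m$ is isolated in the spectrum, $\tau$ and $\beta$ at these energies eventually equal $\tau_{\la_m}$ and $\beta(\la_m)$. It follows that, as $X\to+\infty$,
\[
q_\infty(X)-\tilde p(X)\to0,\qquad\Phi_+^\infty(X,\la_m)^2-\E^{-2\tau_{\la_m}(\la_m)}w_+(\tilde p(X+\cdot);\la_m)\to0.
\]

Since $\hat q-q_\infty\to0$ at $+\infty$, the first relation and \eqref{lin} give $\hat q=\tilde p$. Then $\hat e$ is a Weyl solution of $\tilde p$, so by \eqref{BA}
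\[
\hat e(x)^2=\kappa\,w_+(\tilde p(x+\cdot);\la_m)\,\E^{-2Mx}
\]
for some $\kappa>0$. The factor $w_+$ is almost periodic in $x$ and not identically zero, and $F\to1$ at $+\infty$. Hence the second relation and \eqref{elim} give $\kappa=\kappa_m$. Now \eqref{qinf} says that $q_\infty$ is the limit of the translates $U_m^{t_n,x_n}$ of \eqref{defU}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Boundedness is part of Lemma~\ref{lem:q}. If (i) failed for some $\varepsilon$, there would be points $(t_n,x_n)$ with $t_n\ge n$ and $|x_n-v_mt_n|\ge n$ for all $m\le n$, at which the difference is at least $\varepsilon$. This contradicts Lemma~\ref{lem:free}. Part (ii) is Lemma~\ref{lem:sol}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Suppose that $\|q(t_n,\cdot)-p(t_n,\cdot)\|_\infty\to0$ for some $t_n\to\infty$. This norm is at least $\dist(\la_m,\Sigma)$, so there are no eigenvalues in $\Omega$. Lemma~\ref{lem:free} with $x_n=v(s)t_n$ then gives $\beta(s)=0$ for every $s$.

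The integral in \eqref{defbeta} is thus a continuous integer-valued function of $s$, and so it vanishes identically. By Hopf's lemma, $\partial_\nu\omega_1\ne0$ in the interior of the bands. Hence $|T|=1$ and $R=0$ on $\Sigma$. By \eqref{Gband}, $q(0,\cdot)\in\cT$. Since $q(0,\cdot)-p(0,\cdot)$ tends to zero at $+\infty$, the two functions coincide.
\end{proof}

\end{document}
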